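\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\pcr}{\operatorname{pcr}}

\title{Crossing pairs versus crossing points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a graph with an $x$-monotone drawing in which adjacent edges do not cross, and in which fewer pairs of edges cross than there are crossings between non-adjacent edges in any drawing of the graph. Hence the pair-crossing number differs from the crossing number, no matter how adjacent edges are treated. We also examine Tutte's view that crossings of adjacent edges can be ignored. For the number of crossing points, it is correct for $x$-monotone drawings, and it is false on every closed surface other than the sphere.
\end{abstract}

\section{Introduction}

All graphs in this note are finite and simple. In a {\em drawing} of a graph on a surface, the vertices are distinct points and the edges are simple arcs joining them. We use the same symbol for a vertex or an edge and for its image, and we require that
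\begin{enumerate}
\item the interior of an edge contains no vertex;
\item two edges have finitely many interior points in common, and each of these is a proper crossing;
\item no point is interior to three edges.
\end{enumerate}
A drawing in the plane is {\em $x$-monotone} if its vertices have distinct $x$-coordinates and each edge is the graph of a continuous function of $x$. Edges with a common endpoint are {\em adjacent}; other pairs are {\em independent}.

The {\em crossing number} $\cro(G)$ is the least number of crossing points in a drawing of $G$. The {\em pair-crossing number} $\pcr(G)$ is the least number of pairs of edges that cross. Following Pach and T\'oth \cite{PT00b}, we add the subscript $+$ if adjacent edges are forbidden to cross, and the subscript $-$ if they may cross free of charge. Some drawing with $\cro(G)$ crossings has no adjacent crossings, so
$$\pcr_-(G)\le \pcr(G)\le \pcr_+(G)\le \cro(G)
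\quad\mbox{and}\quad
\pcr_-(G)\le \cro_-(G)\le \cro(G).$$
A superscript $S$ indicates that the drawings are on the closed surface $S$. The plane and the sphere give the same numbers.

Pach and T\'oth \cite{PT00a}, \cite{PT00b} asked whether $\pcr(G)=\cro(G)$ for every graph; see \cite{S} for the history of the problem. They proved that $\cro(G)\le 2\pcr(G)^2$. A series of improvements, starting with Valtr's \cite{V05}, led to the bound $O(\pcr(G)^{3/2})$ of Sol\'e Pi \cite{SP22}. Pelsmajer, Schaefer, and \v Stefankovi\v c \cite{PSS08} showed that one can get a smaller number by counting only the pairs that cross an {\em odd} number of times. Their example consists of arcs joining the two boundary circles of an annulus. For such arcs, however, Gutowski, Jilg, Rutter, and Wolff \cite{GJRW26} recently proved that $\pcr$ and $\cro$ coincide.

Our main result answers the question in the negative, and it does so for all of the above variants at once: the largest of the three pair-crossing numbers can be below the smaller of the two crossing numbers.

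\medskip

\noindent{\bf Theorem 1.} {\em For every closed surface $S$ there is a graph $G$ with
$$\pcr^S_+(G)<\cro^S_-(G)=\cro^S(G).$$
In the case of the plane, $G$ has an $x$-monotone drawing in which adjacent edges do not cross, no two edges cross more than three times, and fewer than $\cro(G)$ pairs of edges cross.}

\medskip

Tutte \cite{T70} expected that crossings of adjacent edges would be easy to remove. Pach and T\'oth \cite{PT04} questioned this when they proved their Hanani--Tutte theorem for $x$-monotone drawings, and asked whether that theorem survives if only independent edges are assumed to cross evenly. Fulek, Pelsmajer, Schaefer, and \v Stefankovi\v c \cite{FPSS13} showed that it does. They also showed \cite{FPSS12} that adjacent crossings cannot be ignored when one minimizes the number of oddly crossing pairs, in $x$-monotone drawings or in general. The next two theorems deal with the number of crossing points. The case $k=0$ of Theorem 2 follows from \cite{FPSS13}.

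\medskip

\noindent{\bf Theorem 2.} {\em If an $x$-monotone drawing of $G$ has $k$ crossings between independent edges, then $G$ has an $x$-monotone drawing with the same vertex positions and at most $k$ crossings altogether.}

\medskip

\noindent{\bf Theorem 3.} {\em For every closed surface $S$ other than the sphere there is a graph $G$ with $\cro^S_-(G)<\cro^S(G)$.}

\medskip

The three theorems are proved in the next three sections. We have not been able to decide whether $\cro_-(G)=\cro(G)$ holds for unrestricted drawings in the plane.

\section{Proof of Theorem 1}

We work with graphs whose edges have positive integer weights. A crossing between edges $e$ and $f$ has {\em cost} $w(e)w(f)$, and the cost of a drawing is the total cost of its crossings. Simulating weights by parallel paths is a standard device, used in \cite{PSS08}. The idea of forcing edges to be monotone by a heavy frame is taken from \cite{FPSS12}.

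Given a weighted graph $G$, let $G^*$ be the unweighted graph obtained by replacing each edge $e$ with $w(e)>1$ by a bundle of $w(e)$ paths of length two. An edge of weight $1$ is kept, and forms a bundle by itself. A drawing of $G$ yields a drawing of $G^*$: run the paths of each bundle side by side, and put their middle vertices next to one end of the bundle, before its first crossing. If $e$ and $f$ cross, they give rise to exactly $w(e)w(f)$ crossing pairs in $G^*$, and each of these pairs crosses as many times as $e$ and $f$ do.

\medskip

\noindent{\bf Lemma 2.1.} {\em Let $G$ be a weighted graph.

{\rm (a)} $G$ has a drawing on $S$ of cost at most $\cro^S(G^*)$.

{\rm (b)} If all weights exceed $1$, then $\cro^S_-(G^*)=\cro^S(G^*)$.}

\medskip

\noindent{\bf Proof.} (a) Take a drawing of $G^*$ with $\cro^S(G^*)$ crossings, none between adjacent edges. Choose one path from each bundle, uniformly and independently. This gives a drawing of $G$. A crossing between the bundles of two distinct edges $e$ and $f$ survives with probability $1/(w(e)w(f))$, and then it costs $w(e)w(f)$. So the expected cost is at most $\cro^S(G^*)$.

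(b) Among the drawings of $G^*$ with $\cro^S_-(G^*)$ independent crossings, take one with the fewest crossings in total. We show that adjacent edges do not cross in it.

Suppose that the two edges at a middle vertex $s$ cross at $p$. Move $s$ to $p$, and delete the portions of both edges between $p$ and the old position of $s$. This removes a crossing and creates none, a contradiction.

Now suppose that $us$ and $us'$ cross at $p$, where $u$ is a vertex of $G$ and $s,s'$ are middle vertices. Exchange their portions between $u$ and $p$, separate the two curves at $p$, and erase any loops. The total number of crossings drops. If a third edge crosses an exchanged portion and was adjacent to its former owner, then by the previous paragraph it is incident to $u$. Hence it is adjacent to the new owner as well. Thus the number of independent crossings does not grow, again a contradiction. $\Box$

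\medskip

By a {\em triangulation} of $S$ we mean the graph of a simplicial triangulation of $S$.

\medskip

\noindent{\bf Lemma 2.2.} {\em In every crossing-free drawing on $S$ of a triangulation $T$ of $S$, all faces are disks bounded by $3$-cycles. If an edge of $T$ lies in exactly two $3$-cycles, then these bound the two faces at that edge.}

\medskip

\noindent{\bf Proof.} If $T$ has $n$ vertices and $\ell$ edges, then $n-\ell/3=\chi(S)$. A crossing-free drawing with $\varphi$ faces satisfies $n-\ell+\varphi\ge\chi(S)$, with equality only if all faces are disks. It also satisfies $3\varphi\le 2\ell$, with equality only if all faces have three sides. So equality holds in both. The two faces at an edge are bounded by different $3$-cycles, because all degrees are at least $3$. $\Box$

\medskip

We now define the weighted graph $G$. Put $m=11$ and $H=10^7$.

Take a cycle $p_0p_1\cdots p_{2m+1}$, and join two further vertices, $q$ and $r$, to all of its vertices. This is a triangulation of the sphere. If $S$ is not the sphere, remove the face $rp_0p_1$ and glue in a triangulation of $S$ with one face removed. Call the resulting triangulation $T$. Each edge $qp_t$ lies in exactly two $3$-cycles of $T$.

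For $1\le t\le 2m$, subdivide $qp_t$ by a vertex $v_t$. The subdivided graph is the {\em frame}, and the path in it corresponding to $qp_t$ is {\em post $t$} ($0\le t\le 2m+1$). For $1\le t\le 2m$, give weight $H+2$ to the upper edge $U_t=p_tv_t$ and weight $H$ to the lower edge $L_t=v_tq$. All other edges of the frame get weight $H^2$.

Finally, for $1\le j\le m$, add two {\em flexible} edges:
$$a_j=p_{j-1}\,p_{m+j+1}\quad\mbox{of weight }500,\qquad\qquad
f_j=v_j\,v_{m+j}\quad\mbox{of weight }3.$$
Set
$$B=\bigl(500\,m(m+1)+3\,m(m-1)\bigr)H=66330\,H,\qquad C=\binom m2 500^2,$$
$$K=B+C+500\cdot 254.$$
Note that $K<10^{12}<H^2$ and $K-B<3H$.

\medskip

\noindent{\bf Lemma 2.3.} {\em $G^*$ has a drawing on $S$ with $K-5$ crossing pairs, in which adjacent edges do not cross and no two edges cross more than three times. In the plane, this drawing can be chosen $x$-monotone.}

\medskip

\noindent{\bf Proof.} We draw $G$ in the plane first. Put $p_t=(t,12)$ and $v_t=(t,0)$, and draw the path $p_0p_1\cdots p_{2m+1}$ horizontally. Post $t$ runs vertically from $p_t$ to $(t,-13)$, and from there straight to the point $q=(11.5,-14)$. The vertex $r$ lies above the horizontal path, and the edge $p_0p_{2m+1}$ passes above $r$. The frame is then crossing-free.

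The flexible edges are linear between consecutive posts, and they meet post $t$ at the following heights.
$$\begin{array}{c|ccccc}
 & t=j-1 & t=j & j<t<m+j & t=m+j & t=m+j+1\\ \hline
a_j & 12 & -1 & j & -1 & 12\\
f_j & & 0 & -1-j & 0 &
\end{array}$$
A slight perturbation removes any triple points. All crossings can be read off the table.

\begin{itemize}
\item The edge $a_j$ crosses $L_j$, $L_{m+j}$, and the $m-1$ edges $U_t$ with $j<t<m+j$. The edge $f_j$ crosses the $m-1$ edges $L_t$ with $j<t<m+j$. Each of these pairs crosses once.
\item For $i\ne j$, the edges $a_i$ and $a_j$ cross three times, and $f_i$ and $f_j$ cross once.
\item The edges $a_j$ and $f_j$ cross twice.
\item For $i\ne j$, the edges $a_j$ and $f_i$ are disjoint. Indeed, on posts $i$ and $m+i$ the height of $f_i$ is $0$, and that of $a_j$, if present, is positive. On the other posts met by both, $f_i$ has height at most $-2$ and $a_j$ has height at least $-1$.
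\end{itemize}

Only independent edges cross. The number of crossing pairs in the corresponding drawing of $G^*$ is
$$B+500\cdot 2m(m-1)+C+9\binom m2+500\cdot 3m
=B+C+500\cdot 253+495=K-5.$$
To make the drawing $x$-monotone, tilt the vertical part of each post slightly towards $q$. If $S$ is not the sphere, draw the rest of $T$ in place of the face $rp_0p_1$, which no flexible edge enters. $\Box$

\medskip

In this drawing $a_j$ pays only once for its two crossings with $f_j$. When every crossing is paid for, one would like to keep $a_j$ below $f_j$ throughout. We show that this cannot be done for many indices $j$ without causing other crossings.

\medskip

\noindent{\bf Lemma 2.4.} {\em Every drawing of $G$ on $S$ has cost at least $K$.}

\medskip

\noindent{\bf Proof.} Consider a drawing of cost less than $K$. Since $K<H^2$, the frame is drawn without crossings, and no edge of weight $H^2$ is crossed. By Lemma 2.2, for $0\le t\le 2m$, posts $t$ and $t+1$ and the edge $p_tp_{t+1}$ bound a face $\Phi_t$ of the frame, which is a disk.

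The endpoints of a flexible edge do not lie on a common face of the frame, and the only frame edges it can cross are the $U_t$ and $L_t$. Hence it stays within the row of faces $\Phi_0,\ldots,\Phi_{2m}$. Therefore $a_j$ crosses the posts $j,\ldots,m+j$, and $f_j$ crosses the posts $j+1,\ldots,m+j-1$. These crossings cost at least $B$. Any further crossing with a post would cost at least $3H>K-B$, so there is none.

Thus every flexible edge traverses consecutive faces $\Phi_t$, once each, from one post to the next. Order the points of post $t$ from the bottom, $q$, to the top, $p_t$. If two flexible edges both meet posts $s$ and $t$, then they cross an odd number of times between these posts if and only if their orders on the two posts differ. We use this fact throughout.

Let $i<j$. On post $j-1$ the edge $a_j$ is at the top, so it is above $a_i$. On post $m+i+1$ the edge $a_i$ is at the top, so it is above $a_j$. Hence $a_i$ and $a_j$ cross, and the crossings among $a_1,\ldots,a_m$ cost at least $C$.

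For arbitrary $i$ and $j$, let
$$c_{ji}=2\cdot\#\{\mbox{crossings of $a_j$ with $U_i$ or $U_{m+i}$}\}
+3\cdot\#\{\mbox{crossings of $a_j$ with $f_i$}\}.$$
Each $U_t$ belongs to exactly one index $i$, and its weight exceeds $H$ by $2$. So the cost of the drawing is at least
$$B+C+500\sum_{i,j}c_{ji},$$
and it is enough to prove that $\sum_{i,j}c_{ji}\ge254$.

First consider $c_{jj}$. If $a_j$ passes above both endpoints of $f_j$, then $c_{jj}\ge4$. If it passes above exactly one of them, then it also crosses $f_j$, so $c_{jj}\ge5$. If it passes below both, then it crosses $f_j$ an even number of times, so $c_{jj}=0$ or $c_{jj}\ge6$. Call $j$ {\em clean} if $c_{jj}=0$. We have shown that $c_{jj}\ge4$ if $j$ is not clean, and that

\smallskip

(1) if $j$ is clean, then $a_j$ is below $f_j$ on each of the posts $j,\ldots,m+j$.

\smallskip

Next let $i<j$. The edge $f_i$ meets post $j-1$, where $a_j$ is at the top, and $f_j$ meets post $m+i+1$, where $a_i$ is at the top. Consequently,

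\smallskip

(2) if $a_j$ does not cross $f_i$, then it is above $f_i$ on the posts $j,\ldots,m+i$, and in particular it crosses $U_{m+i}$;

\smallskip

(3) if $a_i$ does not cross $f_j$, then it is above $f_j$ on the posts $j,\ldots,m+i$, and in particular it crosses $U_j$.

\smallskip

\noindent It follows that $c_{ji}\ge2$ and $c_{ij}\ge2$.

Suppose now that $i$ and $j$ are both clean. If $a_j$ did not cross $f_i$ and $a_i$ did not cross $f_j$, then by (1), (2), and (3) the order on post $j$ would satisfy
$$a_j<f_j<a_i<f_i<a_j,$$
which is absurd. So one of these crossings occurs, and $c_{ji}+c_{ij}\ge5$.

If there are $k$ clean indices, we obtain
$$\sum_{i,j}c_{ji}\ \ge\ 4\binom{11}{2}+\binom k2+4(11-k)
\ =\ 254+\frac{(k-4)(k-5)}2\ \ge\ 254.$$
This contradicts our assumption on the cost. $\Box$

\medskip

By Lemmas 2.1, 2.3, and 2.4,
$$\pcr^S_+(G^*)\le K-5<K\le\cro^S(G^*)=\cro^S_-(G^*).$$
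This proves Theorem 1. $\Box$

\medskip

\noindent{\bf Remark.} Multiplying all weights by an integer $t$ multiplies both bounds by $t^2$. So on every surface the difference $\cro_--\pcr_+$ is unbounded, and infinitely many graphs satisfy $\cro_->(1+10^{-12})\pcr_+$. We have made no attempt to optimize this constant.

\section{Proof of Theorem 2}

We clear the edges one at a time, by pushing the neighbors of an edge along it. A single push may add crossings, but on average it does not. Arguments that average over the choice of a pivot appear in the work of Ailon, Charikar, and Newman \cite{ACN08} on ranking, and in \cite{GJRW26} for the annulus.

At each stage some edges are {\em active}; initially all of them are. Two distinct edges are {\em mates}, written $e\sim g$, if both are active and they have the same left endpoint or the same right endpoint. Let $N(g,h)$ be the number of crossings between $g$ and $h$. The {\em charge} of an $x$-monotone drawing is the sum of $N(g,h)$ over all pairs that are not mates.

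If the right endpoint of one edge is the left endpoint of another, the two edges cannot cross. So the initial charge is $k$. When no edge is active, the charge is the total number of crossings. Hence it is sufficient to prove the following.

\medskip

\noindent{\bf Lemma 3.1.} {\em If there is an active edge, then we can change the drawing, keeping it $x$-monotone and fixing the vertices, so that the charge does not increase and some active edge crosses none of its mates.}

\medskip

Indeed, such an edge can then be made inactive without changing the charge, and we can repeat.

\medskip

\noindent{\bf Proof.} Choose finitely many vertical lines, including one through each vertex and none through a crossing. Take enough of them so that each slab between consecutive lines contains at most one crossing, and so that the slabs next to the lines through vertices contain none. Make every edge linear within each slab, keeping its points on the lines. This does not change the numbers $N(g,h)$. In such a polygonal drawing, two edges cross in a slab exactly when they are in strictly opposite orders on its two sides.

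Let $g\sim e$, and let $I$ be the intersection of their projections to the $x$-axis. At one end of $I$ lies their common vertex. At the other end, one of the two edges is strictly above the other. Call $g$ an {\em upper} mate of $e$ if $g$ is the higher one there, and a {\em lower} mate otherwise. Then $g$ is an upper mate of $e$ if and only if $e$ is a lower mate of $g$.

For an active edge $e$, we define the {\em push along $e$} as follows. On each of the chosen lines that meets $e$, take the points of the upper mates of $e$ that lie strictly below $e$. Move them, keeping their order, to positions immediately above $e$, that is, below everything else that lies above $e$ on this line. Treat the lower mates symmetrically. Choose the new positions generically, and keep the edges linear within the slabs.

No point of a mate is moved at either end of its interval $I$, so the vertices stay fixed. After the push, $e$ crosses none of its mates. Write $g^e$ for the new curve of a mate $g$. All other edges are unchanged. We need two facts.

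\smallskip

(i) {\em If $g\sim e$, and $h$ is a mate of neither $e$ nor $g$, then}
$$N(g^e,h)+N(e^g,h)=N(g,h)+N(e,h).$$

Here $e^g$ is the curve of $e$ after the push along $g$, performed in the original drawing. Assume that $g$ is an upper mate of $e$. Outside $I$ nothing changes. On each line over $I$, the position of $g^e$ relative to $h$ is that of the higher of $e$ and $g$, and the position of $e^g$ relative to $h$ is that of the lower one.

Consider a slab over $I$ through which $h$ passes. If $e$ and $g$ do not cross in it, the same edge can be taken as the higher one on both sides, so the slab contributes equally to the two sides of the identity. If $e$ and $g$ do cross in it, then $h$ crosses neither of them there. So $h$ is above both or below both, and the slab contributes nothing. This proves (i).

\smallskip

(ii) {\em If $g\sim e$ and $h\sim e$, but $g$ and $h$ are distinct and not mates, then $N(g^e,h^e)\le N(g,h)$.}

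\smallskip

Since $g$ and $h$ are active and not mates, one of them shares the left endpoint of $e$ and the other shares its right endpoint. So every vertical line that meets both of them meets $e$. If both are upper mates, or both are lower mates, the push preserves their order on every chosen line. Otherwise $g^e$ and $h^e$ lie on opposite sides of $e$ and do not cross. This proves (ii).

\smallskip

Let $\Delta(e)$ be the change of the charge caused by the push along $e$. By (ii),
$$\Delta(e)\le\sum_{g\sim e}\ \sum_{h\not\sim e,\ h\not\sim g}\bigl(N(g^e,h)-N(g,h)\bigr).$$
Add these inequalities over all active edges $e$. By (i), the terms belonging to $(e,g,h)$ and $(g,e,h)$ cancel. Hence $\sum_e\Delta(e)\le0$, and the push along some active edge does not increase the charge. $\Box$

\section{Proof of Theorem 3}

We use a weighted graph again, and Lemmas 2.1(a) and 2.2.

Let $\Gamma$ consist of a path $uc_1c_2\cdots c_6v$, two pendant edges $c_2x$ and $c_5y$, and two {\em chords} $c_1c_4$ and $c_3c_6$. Draw the path horizontally in the plane, with the pendant edges above it and the chords below it, so that the only crossing is between the chords. Since $S$ is not the sphere, we can remove this crossing by a handle or a crosscap, and obtain an embedding of $\Gamma$ in $S$.

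Thicken $\Gamma$ to a surface $R\subset S$ with boundary, consisting of a triangle for each vertex and a band for each edge. The triangle of a leaf is attached to its band along one side, and we identify the leaf with the opposite corner. Triangulate each band by a zigzag of ten cross-cuts, the first and the last being the sides of the triangles at its ends. Call these cross-cuts {\em gates}. It takes at least four edges to pass along a band, so $R$ is a simplicial complex and each gate lies in exactly two of its $3$-cycles.

Surround $R$ by a collar of triangles in which every new vertex is adjacent to just two consecutive vertices of the boundary of $R$. Then triangulate the rest of $S$ without adding edges at the vertices of $R$. In the resulting triangulation $T$, each gate still lies in exactly two $3$-cycles, and $u,v,x,y$ are pairwise non-adjacent.

Put $H=1000$. In the band of each chord, give weight $3H$ to nine gates and weight $3H+1$ to the tenth. Give weight $H$ to all other gates, and weight $H^2$ to the remaining edges of $T$. Let $G$ be obtained from $T$ by adding three edges:
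$$e=uv\ \mbox{ of weight }1,\qquad f=xv\ \mbox{ of weight }3,\qquad g=uy\ \mbox{ of weight }3.$$

\noindent{\bf Lemma 4.1.} {\em $\cro^S_-(G^*)\le 430H+6$.}

\medskip

\noindent{\bf Proof.} Draw $e$ along $uc_1c_2\cdots c_6v$, draw $g$ along $uc_1c_4c_5y$, and draw $f$ along $xc_2c_3c_6v$, each crossing the gates on its way once. These crossings cost
$$70H+3(60H+1)+3(60H+1)=430H+6.$$
The edges $f$ and $g$ pass through different triangles, so they are disjoint. In the corresponding drawing of $G^*$, put the middle vertices of the bundles of $f$ and $g$ next to $x$ and $y$, respectively. Then each crossing of $e$ with these bundles involves an edge incident to $u$ or $v$, and it is not counted. $\Box$

\medskip

\noindent{\bf Lemma 4.2.} {\em Every drawing of $G$ on $S$ has cost at least $430H+7$.}

\medskip

\noindent{\bf Proof.} Suppose that a drawing has cost at most $430H+6$. This is less than $H^2$, so $T$ is crossing-free and the only edges of $T$ that are crossed are gates. By Lemma 2.2, the triangles of $R$ are faces of $T$, glued together as in $R$. The endpoints of each of $e,f,g$ lie on no common face, so these three edges stay in $R$.

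If we ignore the two extra units of weight in the chords, all gate weights are multiples of $H$, and the cheapest routes for $e,f,g$ together cost $430H$. Therefore each of the three edges takes one of its cheapest routes, crossing each gate on the way once. Thus $g$ uses either the chord $c_1c_4$ or no chord, and $f$ uses either the chord $c_3c_6$ or no chord. We have at most $6$ left to pay for the extra units and for the crossings among $e,f,g$.

Removing the bands of the two chords from $R$ leaves a disk $D$. Let $\gamma_i$ denote the gate at which a chord leaves the triangle of $c_i$. Along the boundary of $D$ we meet, in this cyclic order,
$$u,\ x,\ y,\ v,\ \gamma_6,\ \gamma_4,\ \gamma_3,\ \gamma_1.$$
In $D$, the edge $g$ has an arc from $u$ to $y$ if it uses no chord, and an arc from $\gamma_4$ to $y$ otherwise. Similarly, $f$ has an arc from $x$ to $v$ or an arc from $x$ to $\gamma_3$. Unless both edges use their chords, the endpoints of these two arcs alternate. In that case $f$ and $g$ cross, at a cost of $9$, which is too much.

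So both $f$ and $g$ use their chords, and this costs $6$. If $e$ also uses a chord, it costs one more. If it does not, then it runs in $D$ from $u$ to $v$ and crosses the arc of $f$ from $x$ to $\gamma_3$, which costs $3$ more. Both cases contradict our assumption. $\Box$

\medskip

By Lemmas 2.1(a), 4.1, and 4.2, we have $\cro^S_-(G^*)\le430H+6<\cro^S(G^*)$. This proves Theorem 3. $\Box$

\end{document}
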